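# Long-range scattering in crystals: completeness for Coulomb impurities, and its failure for slower decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gérard and Nier constructed modified wave operators for long-range perturbations of periodic Schrödinger operators. We determine when such operators are complete. They are complete for a Coulomb impurity in every dimension, with no assumption on the band structure. They are also complete for all smooth long-range potentials in dimension two. In every dimension $d\ge3$ and for every $\rho<1$, completeness fails for some crystals and an explicit analytic potential of size $|x|^{-\rho}$. The missing states have their asymptotic quasi-momentum on a conical band crossing.

## 1. Introduction

### Setting

Let $\Gamma\subset\mathbb R^d$ be a lattice, $\mathbb T=\mathbb R^d/\Gamma^*$ the Brillouin torus, and $D=-i\nabla$. Let $q$ be real and $\Gamma$-periodic, locally square integrable if $d\le3$ and bounded if $d\ge4$.

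The operator $H_0=-\Delta+q$ is the direct integral of the operators $H_0(k)=(D+k)^2+q$ on $L^2(\mathbb R^d/\Gamma)$. It has no eigenvalues ([Th]; [RS, §XIII.16]). Its Bloch variety is
$$\Sigma=\{(k,\lambda)\in\mathbb T\times\mathbb R:\lambda\in\sigma(H_0(k))\}.$$

We identify functions $f$ on $\mathbb T$ with periodic functions on $\mathbb R^d$. Then $f(D)$ commutes with $H_0$. The lattice translations are $T_n=e^{in\cdot D}$, $n\in\Gamma$. Let $E_0$ be the joint spectral measure on $\Sigma$ of quasi-momentum and energy, and write $F(D,H_0)=\int F\,dE_0$.

For $0<\rho\le1$, let $\mathcal V^\rho$ be the class of smooth real functions with
$$|\partial^\alpha V(x)|\le C_\alpha\langle x\rangle^{-\rho-|\alpha|}.$$
Let $\mathcal V^\rho_{\rm an}$ be the subclass for which one can take $C_\alpha=C^{1+|\alpha|}|\alpha|!$ outside a fixed ball. We study
$$H=H_0+V_L+V_S,\qquad V_L\in\mathcal V^\rho,$$
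where $V_S$ is real and $\langle x\rangle^{1+\delta_0}V_S(1-\Delta)^{-1}$ is compact for some $\delta_0>0$. The continuous subspace $\mathcal H_c(H)$ equals $\mathcal H_{ac}(H)$ (Section 3).

A *modifier* is a family of real Borel functions $S(t,\cdot)$ on $\Sigma$ such that $U_0(t)=e^{-iS(t,D,H_0)}\to0$ weakly. Its *modified wave operator* is
$$\Omega=\operatorname*{s-lim}_{t\to+\infty}e^{itH}U_0(t).\tag{1.1}$$
It is *complete* if $\operatorname{Ran}\Omega=\mathcal H_c(H)$. Dollard's modifier is
$$S_D=t\lambda+\int_0^tV_L(s\nabla\lambda)\,ds,$$
where the group velocity $\nabla\lambda$ is defined $E_0$-almost everywhere. Results for $t\to-\infty$ follow by complex conjugation.

### Previous results

For short-range perturbations, completeness is known; see Thomas [Th], Birman–Yafaev [BY] and Gérard–Nier [GN1]. For long-range perturbations, Gérard and Nier [GN1] constructed the asymptotic observables and modified wave operators. They did not obtain completeness, and we know of no later proof or counterexample.

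On lattices, Nakamura [N] proved existence on $\mathbb Z^d$. Tadano proved completeness on $\mathbb Z^d$ [T1], on graphene [T2], and on general lattices [T3]. The strongest of these results, [T3], concerns energies near which $\Sigma$ is locally the graph of a single smooth function without critical points. It excludes every energy at which bands cross. Such energies can fill intervals as soon as $d\ge2$.

### New results

**Theorem 1.** Let $q$ be arbitrary. Assume either

- **(a)** $V_L\in\mathcal V^1_{\rm an}$, with $d$ arbitrary; or
- **(b)** $d\le2$ and $V_L\in\mathcal V^\rho$, with $\rho>0$ arbitrary.

Then there is a modifier for which $\Omega$ exists and is complete. If $\rho>1/2$, Dollard's modifier has this property.

In particular, in any three-dimensional crystal, the wave operator for $V=\sum_jZ_j/|x-R_j|$ (a finite sum) is complete with the modifier $t\lambda+(\sum_jZ_j)|\nabla\lambda|^{-1}\log t$.

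Near a point $(k_0,\lambda_0)\in\Sigma$ of multiplicity two, $H_0(k)$ reduces to an analytic matrix $e(k)+b(k)\cdot\sigma$, where $\sigma$ denotes the Pauli matrices. Its eigenvalues are $e\pm|b|$. We call the point a *conical crossing* if:

- the zero set $\mathcal N$ of $b$ is a smooth submanifold of codimension two near $k_0$;
- $db(k_0)$ has rank two;
- $de(k_0)$ does not vanish on $T_{k_0}\mathcal N$.

**Theorem 2.** Suppose that $H_0$ has a conical crossing; such $H_0$, with smooth $q$, exist for every $d\ge3$. Let $0<\rho<1$. There are $V_*\in\mathcal V^\rho_{\rm an}$, given by (6.1), and $c>0$ with the following property. If $g>0$, $V_L\in\mathcal V^\rho$ and
$$\limsup_{|x|\to\infty}|x|^{1+\rho}\,|\nabla(V_L-gV_*)(x)|\le cg,\tag{1.2}$$
then $\mathcal H_{ac}(H)$ contains an infinite-dimensional invariant subspace orthogonal to the range of every modified wave operator.

More generally, this subspace is orthogonal to the range of every limit (1.1) in which $U_0(t)\to0$ weakly and $[U_0(t),T_n]\to0$ strongly for all $n$.

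The last statement covers Isozaki–Kitada dynamics $\mathcal Je^{-itH_0}$ with $[\mathcal J,T_n]$ compact. By (1.2), the failure occurs at arbitrarily weak coupling and on an open set of potentials.

**Corollary.** Fix $d$ and $0<\rho\le1$. A complete modified wave operator exists for every crystal and every $V_L\in\mathcal V^\rho_{\rm an}$ if and only if $d\le2$ or $\rho=1$.

For the larger classes $\mathcal V^\rho$, the theorems decide the same question except when $\rho=1$ and $d\ge3$. We do not know whether analyticity is needed in that case.

### Method

We start from Tadano's idea in [T2]. One changes the fibre Hamiltonian outside the region that matters, so that it becomes smoothly diagonalizable. A smooth diagonalizer commutes with the long-range potential up to a short-range error, and the problem becomes scalar.

In Section 4 we do this locally on $\Sigma$, rather than locally in energy. This handles everything except crossings of codimension at least two. In Section 5 an uncertainty principle shows that a Coulomb field cannot drive a state into these crossings. In Section 6 we make the scalar reduction at the shrinking distance $t^{-\rho}$ from a cone, where the scalar dynamics has an attractor.

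Extra channels in other models were found by Yafaev [Y] for three-body systems, and by Cornean, Herbst and Skibsted [CHS], whose channels arise from spiral attractors in magnetic fields.

## 2. The Bloch variety

Every $(k_0,\lambda_0)\in\Sigma$ has arbitrarily small neighbourhoods $B\times I$, with $B$ a ball and $I$ an interval, such that $\operatorname{Ran}1_I(H_0(k))$ has a real-analytic orthonormal basis $u_1(k),\dots,u_m(k)$ on $B$. In this basis $H_0(k)$ is an analytic Hermitian matrix $M(k)$.

Call the point *regular* if, for some such neighbourhood, the $u_j$ can be chosen to be eigenvectors. The corresponding analytic eigenvalues $\lambda_j(k)$ are allowed to cross. Write $\Sigma=\Sigma_{\rm reg}\sqcup\Sigma_{\rm sing}$.

Call $(k,\lambda)\in\Sigma$ *critical* if there is no $\xi\in\mathbb R^d$ for which the form $\xi\cdot\nabla_kH_0(k)$ is positive definite on $\ker(H_0(k)-\lambda)$. The energy of a critical point is a *threshold*.

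The following lemma is in the spirit of [KP] and [GN2].

**Lemma 2.1.** (a) The projection of $\Sigma_{\rm sing}$ to $\mathbb T$ lies in a countable union of analytic submanifolds of codimension at least two.

(b) There are only countably many thresholds.

*Proof.* The zeros of a nonzero analytic function on a connected manifold lie in countably many analytic hypersurfaces. Indeed, at each zero some derivative of the function vanishes and has nonzero gradient. It suffices to treat one matrix $M(k)$ on $B$.

(a) We use induction on the size of $M$, size one being trivial. We may assume that $M$ is traceless and not identically zero. Near a point where $M\ne0$, it has at least two distinct eigenvalues. Riesz projections then split it analytically into smaller blocks, to which the induction hypothesis applies.

The zeros of $M$ lie in countably many hypersurfaces. In local analytic coordinates, write one of them as $Y=\{k_1=0\}$. Factor $M=k_1^lM_1$, with $l\ge0$ and $M_1|_Y\not\equiv0$. The matrix $M_1$ is Hermitian and traceless. Near points of $Y$ where $M_1\neq0$, it splits into smaller blocks, and hence so does $M$. The remaining points lie in countably many hypersurfaces of $Y$.

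(b) We show that the critical points above a connected analytic submanifold $Y\subset B$ have countably many energies. We use induction on $\dim Y$, dimension zero being trivial.

The number of distinct eigenvalues of $M$ is the rank of $(\operatorname{tr}M^{i+j})_{0\le i,j<m}$. It is therefore maximal on $Y$ outside the zero set of a nonzero analytic function. That zero set is covered by the induction hypothesis.

Elsewhere, each eigenvalue $\lambda(k)$ and its full eigenprojection $\Pi(k)$ are locally analytic on $Y$. For $\xi$ tangent to $Y$,
$$\Pi\,(\xi\cdot\nabla H_0)\,\Pi=d\lambda(\xi)\,\Pi .$$
So $d\lambda=0$ at critical points. Locally, either $\lambda$ is constant, or the zeros of $d\lambda$ are covered by the induction hypothesis. ∎

## 3. Propagation estimates

This section collects essentially known facts (see [GN1, GN2]) in the form we need.

Put $H_L=H_0+V_L$. Let $\mathcal E$ be the countable set of thresholds and eigenvalues of $H_L$. For a trigonometric polynomial $X:\mathbb T\to\mathbb R^d$, put
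$$A=\tfrac12\big(x\cdot X(D)+X(D)\cdot x\big)=\sum_{|n|\le R}\ell_n(x)T_n,$$
where the $\ell_n$ are affine functions. The operator $A$ generates the flow of $X$ in momentum space, and $e^{isA}$ preserves $H^2$ and the Schwartz space.

Since $A$ commutes with $q$, we have $i[H_0,A]=2X(D)\cdot D$. All further commutators with $A$ are Fourier multipliers of size $O(\langle D\rangle)$. The iterated commutators of $V_L$ with $A$ are finite sums $\sum v_n(x)T_n$, with $v_n$ symbols of order $-\rho$. Hence all iterated commutators of $A$ with $\zeta(H_L)$, $\zeta\in C_c^\infty$, are bounded.

Call a bounded open interval $I$ *good* if, for some such $A$,
$$1_I(H_L)\,i[H_L,A]\,1_I(H_L)\ge1_I(H_L).$$
By Mourre's theorem [M], $H_L$ is then purely absolutely continuous in $I$. Theorem 1.1 of [HSS], whose hypotheses are this inequality and the commutator bounds above, gives
$$\|1_{A\le a+t/2}\,e^{-itH_L}\zeta(H_L)1_{A\ge a}\|=O(t^{-\infty}),\qquad t\to+\infty,\tag{3.1}$$
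for $\zeta\in C_c^\infty(I)$ and $a\in\mathbb R$. The vectors $\zeta(H_L)1_{A\ge a}\varphi$ form a dense subset $\mathcal C_I$ of $\operatorname{Ran}1_I(H_L)$.

**Lemma 3.1.** Every $\lambda_0\notin\mathcal E$ lies in a good interval. For each good $I$ there are $\varepsilon,v>0$ such that, for all $\zeta\in C_c^\infty(I)$ and $a\in\mathbb R$,
$$\|1_{|x|\le2\varepsilon|t|}\,e^{-itH_L}\zeta(H_L)1_{\pm A\ge a}\|=O(|t|^{-\infty}),\qquad t\to\pm\infty,\tag{3.2}$$
$$1_{|x|\ge vt}\,e^{-itH_L}1_I(H_L)\to0\quad\text{strongly as }t\to+\infty.\tag{3.3}$$

*Proof.* Since $\lambda_0$ is not a threshold, each point of $\mathbb T$ has a neighbourhood, an interval $I'\ni\lambda_0$ and a vector $\xi$ such that $\xi\cdot\nabla H_0(k)\ge3$ on $\operatorname{Ran}1_{I'}(H_0(k))$ throughout that neighbourhood. This follows from continuity of Riesz projections.

Patch finitely many of these vectors with a partition of unity, and approximate the result uniformly by a trigonometric polynomial $X$. The fibre of $i[H_0,A]$ is $X(k)\cdot\nabla H_0(k)$. So $i[H_0,A]\ge2$ on a spectral interval of $H_0$ around $\lambda_0$.

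The operator $\zeta(H_L)-\zeta(H_0):L^2\to H^2$ is compact, and $[V_L,A]$ is $H_0$-compact. Thus the same estimate holds for $H_L$ up to a compact error. Since $\lambda_0$ is not an eigenvalue, shrinking the interval makes it good.

If $u$ is supported in $|x|\le L$, with $L\ge1$, then $Au$ is supported in $|x|\le L+R$ and $\|Au\|\le CL\|u\|$. Hence $\|A^Nu\|\le(C'L)^N\|u\|$ for $N=\lfloor L\rfloor$, and
$$\|1_{|A|\ge2C'L}\,1_{|x|\le L}\|\le2^{-\lfloor L\rfloor}.$$
Together with (3.1), this gives (3.2) for $t>0$. For $t<0$, use the pair $(-H_L,-A)$.

For (3.3), let $\tilde H=\zeta(H_L)$, where $\zeta\in C_c^\infty$ is real and $\zeta(\lambda)=\lambda$ on $I$. All iterated commutators of $\tilde H$ with $x_j$ are bounded. Put $c=1+\|[x_j,\tilde H]\|$. We use the identity
$$[P^N,Q]=\sum_{l=1}^N\binom Nl\operatorname{ad}_P^l(Q)\,P^{N-l}.\tag{3.4}$$
With Duhamel's formula and induction on $N$, it gives
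$$\|x_j^Ne^{-it\tilde H}\varphi\|\le(ct)^N\|\varphi\|+O(t^{N-1})$$
for compactly supported $\varphi$. Thus $\limsup\|1_{|x_j|\ge2ct}e^{-it\tilde H}\varphi\|\le2^{-N}\|\varphi\|$ for all $N$. Density gives (3.3). ∎

**Lemma 3.2.** The limits $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_L}P_c(H_L)$ exist, and $\operatorname{Ran}W_+=\mathcal H_c(H)$.

*Proof.* This is Enss's argument, in the form of [Da]. The operator $V_S(H_L+i)^{-1}\langle x\rangle^{1+\delta_0}$ is bounded, so (3.2) and Cook's method give existence.

Let $I$ be good, let $\zeta\in C_c^\infty(I)$ be real, and put $P_+=1_{A\ge0}$, $P_-=1-P_+$. Then $(W_\pm-1)\zeta(H_L)P_\pm$ is a norm-convergent integral of compact operators. Hence
$$\zeta(H)=W_+\zeta(H_L)P_++W_-\zeta(H_L)P_-+K$$
with $K$ compact.

Suppose that $\psi=\zeta(H)\psi\in\mathcal H_c(H)$ is orthogonal to $\operatorname{Ran}W_+$. Taking the expectation in $e^{-itH}\psi$ gives
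$$\|\psi\|\le\|P_-e^{-itH_L}\zeta(H_L)W_-^*\psi\|+\|Ke^{-itH}\psi\|.$$
The first term tends to zero by (3.1) and density. The second tends to zero in time average, by the RAGE theorem. So $\psi=0$. This suffices, because good intervals cover all but countably many energies. ∎

If $U_0(t)\to0$ weakly, the range of (1.1) is orthogonal to all eigenvectors. The limit therefore exists for $H$ exactly when it exists for $H_L$, and the two ranges correspond under $W_+$. **From now on we take $V_S=0$ and write $V=V_L$, $\mathcal H_c=\mathcal H_c(H)$.**

**Lemma 3.3** (cf. [GN1])**.** There is a projection-valued measure $E^+$ on $\Sigma$, acting in $\mathcal H_c$, such that
$$\int F\,dE^+=\operatorname*{s-lim}_{t\to\infty}e^{itH}F(D,H_0)e^{-itH}\quad\text{on }\mathcal H_c$$
for $F\in C_0(\mathbb T\times\mathbb R)$ and for $F\in C(\mathbb T)$. Its energy marginal is the spectral measure of $H|_{\mathcal H_c}$.

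*Proof.* The operator $[H,T_n]\langle x\rangle^{1+\rho}$ is bounded. By (3.2), $e^{itH}T_ne^{-itH}$ converges on each $\mathcal C_I$, and hence on $\mathcal H_c$. The limits $T_n^+$ commute with $e^{isH}$ and preserve $\mathcal H_c$, so they form a unitary representation of $\Gamma$ there.

Let $E^+$ be the joint spectral measure of this representation and $H$. Since $\zeta(H)-\zeta(H_0)$ is compact, the formula holds for $F=e^{in\cdot k}\zeta(\lambda)$. It extends by density. Taking $F$ to vanish on $\Sigma$ shows that $E^+$ is carried by $\Sigma$. ∎

Every modified wave operator intertwines $E_0$ with $E^+$. For the more general limits in Theorem 2, we still have $T_n^+\Omega=\Omega T_n$. In either case,
$$E^+(Y\times\mathbb R)\,\Omega=\Omega\,1_Y(D)=0\quad\text{for every null set }Y\subset\mathbb T.\tag{3.5}$$

## 4. The regular part

### Reduction to a smooth matrix symbol

Fix a real $\chi\in C_c^\infty(\{|y|<1\})$ equal to $1$ near $0$. For $\varepsilon>0$ and $t\ge1$, put
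$$V_t(x)=(1-\chi(x/\varepsilon t))V(x).$$
Decomposing into the shells $|x|\sim2^lt$, $l\ge0$, and rescaling each shell gives
$$V_t(x)=\int e^{ip\cdot x}\nu_t(p)\,dp,\qquad\int|p|^j|\nu_t(p)|\,dp\le C_jt^{-\rho-j}\quad(j\ge0).\tag{4.1}$$

Take $B,I,u_j,M$ as in Section 2, using normalized measure on $\mathbb R^d/\Gamma$. Let $\theta\in C_c^\infty(B;[0,1])$ equal $1$ on a ball $B'\ni k_0$. Define $J:L^2(\mathbb R^d;\mathbb C^m)\to L^2(\mathbb R^d)$ by
$$J\varphi(x)=(2\pi)^{-d/2}\sum_j\int e^{ik\cdot x}\theta(k)u_j(k,x)\hat\varphi_j(k)\,dk .$$
Then $J^*J=\theta(D)^2$, and $JJ^*$ has fibres $\theta(k)^21_I(H_0(k))$.

Following the idea of [T2], replace $M$ by any smooth, compactly supported Hermitian matrix $h$ on $\mathbb R^d$ that agrees with $M$ near $\operatorname{supp}\theta$. Then
$$H_0J=Jh(D),\qquad f(D)J=Jf(D)\quad\text{for periodic }f.$$

The operator $e^{-ip\cdot x}Je^{ip\cdot x}$ is obtained from $J$ by translating $\theta u_j$ in $k$. It is therefore norm-smooth in $p$, with bounded derivatives. Taylor expansion in $p$ gives
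$$\|V_tJ-JV_t\|=O(t^{-1-\rho}),\qquad\|1_{|x|\le\varepsilon t}\,J\chi_1(x/t)\|=O(t^{-\infty})\tag{4.2}$$
for every $\chi_1\in C_c^\infty(\{|y|>\varepsilon\})$.

### The scalar problem

The next lemma uses the methods of Hörmander [H1] and Sigal [Si].

**Lemma 4.1.** Let $\lambda\in C_c^\infty(\mathbb R^d)$ be real. For large $t_0$ there is a real solution of
$$\partial_tS=\lambda(k)+V_t(\nabla_kS),\qquad t\ge t_0,$$
such that $\partial_k^\alpha S=O(t)$ for $|\alpha|\ge1$, and $\nabla S=t\nabla\lambda+O(t^{1-\rho'})$ for $0<\rho'<\rho$. Moreover,
$$\|(V_t(x)-V_t(\nabla S(t,D)))e^{-iS(t,D)}\varphi\|\le Ct^{-1-\rho}\|\langle x\rangle\varphi\|.\tag{4.3}$$
If $U(t)$ is the propagator of $\lambda(D)+V_t(x)$ from time $t_0$, then $e^{iS(t,D)}U(t)$ converges strongly.

*Proof.* Solve $\dot x=\nabla\lambda(k)$, $\dot k=-\nabla V_t(x)$, with $x(t_0)=0$ and $k(t_0)=\xi$. The differentiated integral equations give
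$$|\partial_\xi x(t)|\le Ct\sup_{s\le t}|\partial_\xi k(s)|,\qquad|\partial_\xi k(t)-1|\le Ct_0^{-\rho}\sup_{s\le t}|\partial_\xi k(s)|.$$
For large $t_0$, the map $\xi\mapsto k(t,\xi)$ is thus a diffeomorphism whose derivative is close to the identity. Since $t^j\nabla^{j+1}V_t=O(t^{-1-\rho})$, the same argument gives inductively $\partial_\xi^\alpha k=O(1)$ and $\partial^\alpha_\xi x=O(t)$ for $|\alpha|\ge1$.

The method of characteristics now gives $S$, with $\nabla S(t,k(t,\xi))=x(t,\xi)$. The estimate for $\nabla S-t\nabla\lambda$ follows from $k(s)-k(t)=O(s^{-\rho})$ for $s\le t$.

Put $G(t)=e^{iS}V_t(x)e^{-iS}-V_t(\nabla S(t,D))$. Then $\widehat{G\varphi}=\int\Delta_p\,\nu_t(p)\,dp$, where
$$\Delta_p(k)=e^{i(S(k)-S(k-p))}\hat\varphi(k-p)-e^{ip\cdot\nabla S(k)}\hat\varphi(k).$$
Taylor's formula gives $\|\Delta_p\|\le C(|p|+t|p|^2)\|\langle x\rangle\varphi\|$. With (4.1), this proves (4.3).

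Commuting with $x=i\nabla_k$ multiplies the two terms of $\Delta_p$, up to a common sign, by $\nabla S(k)-\nabla S(k-p)$ and $\nabla^2S(k)p$. These factors are $O(t|p|)$, and they differ by $O(t|p|^2)$. Hence
$$\|[x,G(t)]\varphi\|\le C\|\langle x\rangle\varphi\|\int(t|p|^2+t^2|p|^3)|\nu_t|\,dp\le Ct^{-1-\rho}\|\langle x\rangle\varphi\|.$$
The vector $\varphi(t)=e^{iS}U(t)\varphi$ solves $i\dot\varphi=G(t)\varphi$, with $G(t)$ self-adjoint. For Schwartz data, Gronwall's inequality bounds $\|\langle x\rangle\varphi(t)\|$ uniformly. So $\dot\varphi$ is integrable, and density finishes the proof. ∎

### The range of the wave operator

**Proposition 4.2.** For every $d$ and $V\in\mathcal V^\rho$, there is a modifier such that $\Omega$ exists and
$$\operatorname{Ran}\Omega=E^+(\Sigma_{\rm reg})\mathcal H_c.$$
If $\rho>1/2$, one can use $S_D$.

*Proof.* Fix $(k_0,\lambda_0)\in\Sigma_{\rm reg}$ with $\lambda_0\notin\mathcal E$. This point is not critical. We can therefore choose $B$, a good $I$, and $\varepsilon>0$ so that (3.2) holds, $M=\operatorname{diag}(\lambda_j)$, and $|\nabla\lambda_j|\ge2\varepsilon$ on $B$.

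Take $h$ diagonal, using the same extension for identical $\lambda_j$. Lemma 4.1 gives $\mathbf S=\operatorname{diag}(S_j)$. On $O=\Sigma\cap(B'\times I)$, define
$$S(t,k,\lambda_j(k))=S_j(t,k).$$
This is consistent $E_0$-almost everywhere, since distinct analytic functions agree only on a null set.

*Existence.* Let $\hat\varphi\in C_c^\infty$. The derivative of $e^{itH}Je^{-i\mathbf S}\varphi$ is
$$ie^{itH}\big[(V-V_t)J+(V_tJ-JV_t)+J(V_t-V_t(\nabla\mathbf S))\big]e^{-i\mathbf S}\varphi .$$
The last two terms are integrable by (4.2) and (4.3). For large $t$, we have $|x-\nabla S_j|\ge\varepsilon t/2$ when $|x|\le\varepsilon t$ and $k\in\operatorname{supp}\theta$. Integration by parts in $k$ gives
$$\|1_{|x|\le\varepsilon t}Je^{-i\mathbf S}\varphi\|=O(t^{-\infty}).$$
This handles the first term, and also shows weak convergence of $Je^{-i\mathbf S}\varphi$ to zero. Thus
$$\Omega_O=\operatorname{s-lim}e^{itH}e^{-iS(t,D,H_0)}E_0(O)$$
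exists. It intertwines $E_0$ and $E^+$, so its range lies in $E^+(O)\mathcal H_c$.

*The reverse inclusion.* Let $U(t)$ be the propagator of $h(D)+V_t$. For $\psi\in\mathcal C_I$, the derivative of $U(t)^*J^*e^{-itH}\psi$ is integrable by (3.2) and (4.2). By density and Lemma 4.1, the limit $\varphi=\lim e^{i\mathbf S}J^*e^{-itH}\psi$ exists for all $\psi\in\operatorname{Ran}1_I(H)$.

Let $\psi\in E^+(O)\mathcal H_c$. Approximating $1_O$ by functions in $C_c(B'\times I)$ shows that $(1-E_0(O))e^{-itH}\psi\to0$. Hence
$$e^{-itH}\psi=E_0(O)JJ^*e^{-itH}\psi+o(1)=e^{-iS(t,D,H_0)}E_0(O)J\varphi+o(1).$$
So $\psi\in\operatorname{Ran}\Omega_O$.

*Gluing.* Countably many sets $O$ cover $\Sigma_{\rm reg}\setminus(\mathbb T\times\mathcal E)$. Make them disjoint and use the local $S$ on each piece, setting it to zero before its initial time. The uncovered part of $\Sigma$ is $E_0$-null, by Lemma 2.1 and because $H_0$ has no eigenvalues. Also $E^+(\mathbb T\times\mathcal E)=0$. By the intertwining property, the resulting $\Omega$ has the stated range.

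Finally, let $\rho>1/2$ and choose $1/2<\rho'<\rho$. On each piece, for large $t$,
$$\partial_t(S-S_D)=V(\nabla S_j)-V(t\nabla\lambda_j)=O(t^{-\rho-\rho'}).$$
So $S-S_D$ converges almost everywhere. Replacing $S$ by $S_D$ only multiplies $\Omega$ on the right by a unitary operator. ∎

**Proof of Theorem 1(b).** If $d\le2$, then $\Sigma_{\rm sing}$ is countable by Lemma 2.1. The energy marginal of $E^+$ has no atoms, so $E^+(\Sigma_{\rm sing})=0$. Apply Proposition 4.2. ∎

## 5. The Coulomb case

**Proposition 5.1.** Let $V\in\mathcal V^1_{\rm an}$. Let $Y\subset\mathbb T$ be compact, and suppose that a real $f\in C^\infty(\mathbb T)$ satisfies $f=0$ and $\nabla f\ne0$ on $Y$. Then $E^+(Y\times\mathbb R)=0$.

Every submanifold of positive codimension is a countable union of such sets $Y$. So this proposition, Lemma 2.1 and Proposition 4.2 prove **Theorem 1(a)**.

The idea is that a state with asymptotic quasi-momentum in $Y$ must concentrate exponentially within distance $1/t$ of $\{f=0\}$. This is incompatible with its being confined to a ball of radius $vt$.

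*Proof.* Let $I$ be good and let $\psi=E^+(Y\times I)\psi$. We must show that $\psi=0$. Take $\varepsilon,v$ from Lemma 3.1, and let $U(t)$ be the propagator of $H_0+V_t$.

By (3.2), Cook's method and density, $U(t)^*e^{-itH}\psi$ has a limit $\tilde\psi$. Put $\psi(t)=U(t)\tilde\psi=e^{-itH}\psi+o(1)$. Write $f$ for $f(D)$, and put $P=tf(D)$. Lemmas 3.1 and 3.3 give
$$f^N\psi(t)\to0\ \ (N\ge1),\qquad1_{|x|\le2\varepsilon t}\psi(t)\to0,\qquad1_{|x|\ge vt}\psi(t)\to0.\tag{5.1}$$

*Step 1: all moments of $P$ are bounded.* Since $f$ commutes with $H_0$, the first limit in (5.1) and (3.4) give
$$\|f^N\psi(t)\|\le\sum_{j=1}^N\binom Nj\int_t^\infty\|\operatorname{ad}_f^j(V_s)f^{N-j}\psi(s)\|\,ds.\tag{5.2}$$
By (4.1) with $\rho=1$,
$$\begin{aligned}\operatorname{ad}_f^j(V_t)&=\int e^{ip\cdot x}\big(f(D+p)-f(D)\big)^j\nu_t(p)\,dp\\&=\sum_{|\alpha|=j}\frac{j!}{\alpha!}(D^\alpha V_t)(x)\,(\nabla f)^\alpha(D)+O_j(t^{-2-j}).\end{aligned}\tag{5.3}$$
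In particular, its norm is $O(t^{-1-j})$. Induction in (5.2) gives $\|f^N\psi(t)\|=O(t^{-N})$. Thus
$$a_N:=\limsup_{t\to\infty}\|P^N\psi(t)\|<\infty.$$

*Step 2: the non-analytic cutoff in $V_t$ does not contribute.* We claim that, for all $n$ and $\alpha$,
$$1_{|x|\le\varepsilon t}\,(\nabla f)^\alpha(D)P^n\psi(t)\to0.\tag{5.4}$$
Let $\chi_2\in C_c^\infty(\{|y|<2\varepsilon\})$ be real and equal to $1$ on $|y|\le\varepsilon$. Write $\chi_2$ also for $\chi_2(x/t)$. Since $[\chi_2,(\nabla f)^\alpha(D)]=O(1/t)$, it suffices to show that
$$\|\chi_2P^n\psi(t)\|^2=\langle\psi(t),P^n\chi_2^2P^n\psi(t)\rangle\to0.$$

The operators $\operatorname{ad}_P^j(\chi_2^2)$ are bounded uniformly in $t$, by the Fourier formula used in (5.3). So the vector $P^n\chi_2^2P^n\psi(t)$ is bounded, by (3.4) and Step 1. Its part in $|x|\ge2\varepsilon t$ is $O(t^{-\infty})$, because $f^n$ is a sum of lattice translations with rapidly decreasing coefficients. The second limit in (5.1) now proves the claim.

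*Step 3: factorial bounds.* On $|x|\ge\varepsilon t$ we have $V_t=V$. For large $t$, analyticity gives
$$|\partial^\alpha V|\le C^{1+j}j!\,(\varepsilon t)^{-1-j},\qquad|\alpha|=j,$$
in that region. By (5.3) and (5.4), there is a constant $K$, independent of $j\ge1$ and $n\ge0$, such that
$$\limsup_{t\to\infty}t^{1+j}\|\operatorname{ad}_f^j(V_t)P^n\psi(t)\|\le K^jj!\,a_n .$$
Insert this into (5.2), and use $t^N\int_t^\infty s^{-N-1}ds=1/N$. We obtain
$$\frac{a_N}{N!}\le\frac1N\sum_{j=1}^NK^j\frac{a_{N-j}}{(N-j)!}.$$
By induction, $a_N\le K^NN!\,\|\psi\|$.

*Step 4: the uncertainty principle.* Let $\mu_t$ be the spectral measure of $P$ in the state $\psi(t)$. These measures are tight. Along some sequence $t_l\to\infty$, they converge weakly to a measure $\mu$ of mass $\|\psi\|^2$. By Step 3,
$$\int\eta^{2N}d\mu(\eta)\le(K^NN!)^2\|\psi\|^2.$$
So $\mu$ has an exponential moment, and
$$\hat\mu(s)=\lim_l\langle\psi(t_l),e^{ist_lf(D)}\psi(t_l)\rangle$$
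is real-analytic on $\mathbb R$.

Choose $\vartheta\in C^\infty(\mathbb T)$ equal to $1$ on $Y$, with $|\nabla f|\ge c_1>0$ on its support. Then $(1-\vartheta(D))\psi(t)\to0$. Using the last limit in (5.1), we get
$$|\hat\mu(s)|\le\|\psi\|^2\limsup_{t\to\infty}\|1_{|x|\le vt}\,e^{istf(D)}\vartheta(D)\,1_{|x|\le vt}\|.$$
Expand $e^{istf(D)}\vartheta(D)=\sum_nc_n(t)T_n$. Only the $O(t^d)$ terms with $|n|\le2vt$ contribute. If $c_1|s|>2v+1$, the phase $stf(k)-n\cdot k$ has gradient of length at least $t$ on $\operatorname{supp}\vartheta$. These coefficients are therefore uniformly $O(t^{-\infty})$.

Hence $\hat\mu(s)=0$ for large $|s|$. By analyticity, $\|\psi\|^2=\hat\mu(0)=0$. ∎

## 6. Proof of Theorem 2

### 6.1. Conical crossings exist

Fefferman and Weinstein [FW, Theorem 5.1] give smooth honeycomb potentials on $\mathbb R^2$ with the following property. At a point $K$, the fibre operator has an eigenvalue $\mu_*$ of multiplicity two, and the two nearby eigenvalues are
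$$\mu_*\pm c_*|k'-K|(1+o(1)),\qquad c_*>0.$$

Regard such a potential as a function on $\mathbb R^2\times\mathbb R^{d-2}$, with a small period $L$ in the extra variables. The fibre eigenvalues are $\mu_j(k')+|k''+n|^2$, with $n\in(2\pi/L)\mathbb Z^{d-2}$. Take $k_0=(K,k_0'')$ with $|k_0''|=1$. For small $L$, the eigenvalue $\mu_*+1$ at $k_0$ is exactly double.

Here $\mathcal N=\{k'=K\}$, the gap opens linearly away from $\mathcal N$, and $e|_{\mathcal N}=\mu_*+|k''|^2$. So this is a conical crossing.

### 6.2. Coordinates and the potential

Now take any conical crossing. We have $\ker db(k_0)=T_{k_0}\mathcal N$, and $de(k_0)$ is nonzero on this space. So there are linear coordinates $k-k_0=(k',k'')\in\mathbb R^2\times\mathbb R^{d-2}$ in which
$$|db(k_0)(k',k'')|=|k'|,\qquad de(k_0)(k',k'')=\omega\cdot k'',\qquad\omega=(1,0,\dots,0).$$
We use the dual coordinates $x=(x',x'')$, and Euclidean norms in these coordinates. We identify $\mathbb R^2$ with $\mathbb C$.

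Locally $\mathcal N=\{k'=\gamma(k'')\}$, with $\gamma(0)=0$ and $d\gamma(0)=0$. Put $\kappa=k'-\gamma(k'')$. Then $b(k)=\Lambda(k)\kappa$, where $\Lambda$ is smooth and $\Lambda(k_0):\mathbb R^2\to\mathbb R^3$ is an isometry. Off $\mathcal N$, the upper band $\lambda_+=e+|b|$ therefore satisfies
$$\nabla\lambda_+(k)=(\kappa/|\kappa|,\ \omega)+O(|k-k_0|).$$

Set
$$\beta=\frac{1+\rho}2,\qquad y_0=\frac1{1+i\beta},\qquad w=y_0-\frac{\rho-i\beta}{2\beta^2}.$$
For a small $\tau\in(0,1/2)$, to be fixed below, define
$$V_*(x)=\beta^2r^{-2-\rho}\,\big|x'-w\,r^{1+i\beta}\big|^2,\qquad r=(1+\tau|x'|^2+|x''|^2)^{1/2}.\tag{6.1}$$
Near the direction of propagation, this is a shallow well whose centre follows a logarithmic spiral.

The function $V_*$ extends holomorphically to complex balls around $x$ of radius proportional to $\langle x\rangle$, and is $O(\langle x\rangle^{-\rho})$ there. Cauchy's estimates give $V_*\in\mathcal V^\rho_{\rm an}$.

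We assume (1.2) with $c=\tau$ in the present coordinates. Returning to the original coordinates only changes $c$.

### 6.3. A classical attractor

Introduce the rescaled, rotating variables
$$y=t^{-1-i\beta}x',\qquad\eta=g^{-1}t^{\rho-i\beta}\kappa.$$
We shall see that, in the time $\log t$, they approximately follow the vector field $\mathcal X$ given by
$$y'=-(1+i\beta)y+\eta/|\eta|,\qquad\eta'=(\rho-i\beta)\eta-2\beta^2(y-w).\tag{6.2}$$

The point $(y_0,1)$ is an equilibrium. In the real coordinates of $(y-y_0,(\eta-1)/\beta)$, the linearization there is
$$-(1-\beta)\,\mathrm{Id}+\beta\begin{pmatrix}-1&1&0&0\\-1&-1&0&1\\-2&0&1&1\\0&-2&-1&1\end{pmatrix}.$$
The integer matrix has characteristic polynomial $z^2(z^2+2)$. So every eigenvalue of the linearization has real part
$$-(1-\beta)=-\frac{1-\rho}2<0.$$

By Lyapunov's theorem, there are a positive definite quadratic form $Q$ in $(y-y_0,\eta-1)$ and constants $\delta,c_0>0$, all depending only on $\rho$, such that
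$$\mathcal XQ\le-c_0Q\quad\text{and}\quad|\eta-1|\le\tfrac12\qquad\text{on }\{Q\le\delta\}.\tag{6.3}$$

Let $F$ be smooth and nonincreasing, with $F=1$ on $(-\infty,\frac12]$ and $F=0$ on $[1,\infty)$. Define
$$a(t,x,k)=F\Big(\frac Q\delta\Big)\,F\Big(\frac{|x''/t-\omega|^2}{\tau^2}\Big)\,F\Big(\frac{|k''|^2}{\tau^4}\Big).$$
On its support, $t/2\le|x|\le Ct$, and $|b|$ is comparable to $t^{-\rho}$.

Take $J$ and $h$ from Section 4 for this crossing, and take $V_t$ with $\varepsilon=1/4$. For small $\tau$ and large $t$, we have $h=e+b\cdot\sigma$ and $V_t=V$ near $\operatorname{supp}a$.

Let $\mathcal M$ be the class of scalar or matrix symbols, defined for large $t$, such that
$$|(t\partial_t)^l\partial_x^\alpha\partial_k^{\alpha'}m|\le C_{l\alpha\alpha'}\,t^{-|\alpha|+\rho|\alpha'|}.$$
Then $a\in\mathcal M$. On $\operatorname{supp}a$, the same estimates hold for $\nabla\lambda_+$, for $t^{-\rho}/|b|$, and for the upper-band projection $\Pi=\frac12(1+b\cdot\sigma/|b|)$.

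Let $\mathcal D=\partial_t+\nabla\lambda_+\cdot\nabla_x-\nabla V\cdot\nabla_k$ be the derivative along the classical flow.

**Lemma 6.1.** If $\tau$ is small enough, independently of $g$ and $V$, then for large $t$
$$\mathcal Da=a_1+a_2,\qquad0\le a_1\in t^{-1}\mathcal M,\qquad a_2\in t^{-1-\rho}\mathcal M.$$

*Proof.* We work on $\operatorname{supp}a$. The $O$-constants below do not depend on $\tau$, $g$ or $V$, and $o(1)$ refers to $t\to\infty$. We have
$$|k-k_0|=O(\tau^2)+o(1),\qquad r/t=1+O(\tau)+o(1),\qquad\nabla_{x'}r=O(\tau).$$
Differentiating (6.1) and using (1.2) gives
$$g^{-1}t^{1+\rho-i\beta}\nabla_{x'}V=2\beta^2(y-w)+O(\tau)+o(1),\qquad g^{-1}t^{1+\rho}\nabla_{x''}V=O(1).$$
Also $\mathcal D\kappa=-\nabla_{x'}V+d\gamma\,\nabla_{x''}V$, where $d\gamma=O(\tau^2)$. With the formula for $\nabla\lambda_+$, we obtain
$$t\mathcal D(y,\eta)=\mathcal X(y,\eta)+O(\tau)+o(1),$$
$$t\mathcal D(x''/t-\omega)=-(x''/t-\omega)+O(\tau^2)+o(1).$$

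Where $Q\ge\delta/2$, it follows from (6.3) that
$$t\mathcal DQ\le-c_0\delta/2+O(\tau)+o(1).$$
Where $|x''/t-\omega|^2\ge\tau^2/2$, we have
$$t\mathcal D|x''/t-\omega|^2\le-\tau^2+O(\tau^3)+o(1).$$
Both right-hand sides are negative for small $\tau$ and large $t$. Since $F'\le0$, the terms in which $\mathcal D$ falls on the first two factors of $a$ are nonnegative. Their sum is $a_1$. The remaining term lies in $t^{-1-\rho}\mathcal M$, because $\mathcal Dk''=-\nabla_{x''}V$. ∎

### 6.4. A quantum observable that almost increases

Fix $\tau$ as in the lemma, and let $\operatorname{Op}$ denote Weyl quantization. Dilating $x$ by $t$ turns $\mathcal M$ into the standard semiclassical symbol class, with parameter $\hbar=t^{\rho-1}$. For $m\in\mathcal M$ we use two standard facts [H2, §18.6]:

- $\|\operatorname{Op}(m)\|\le C$ (Calderón–Vaillancourt);
- if the matrix $m$ is nonnegative, then $\operatorname{Op}(m)\ge-C\hbar$ (the sharp Gårding inequality for systems).

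We also have
$$\partial_t\operatorname{Op}(m)+i[h(D)+V_t,\operatorname{Op}(m)]=\operatorname{Op}\big(i[h,m]+\mathcal Lm\big)+O(t^{\rho-2}),\tag{6.4}$$
where
$$\mathcal Lm=\partial_tm+\tfrac12(\nabla h\cdot\nabla_xm+\nabla_xm\cdot\nabla h)-\nabla V_t\cdot\nabla_km\in t^{-1}\mathcal M.$$
To check (6.4), write $h$ and $V_t$ as Fourier integrals. Use the exact formulas
$$e^{iz\cdot D}\operatorname{Op}(m)=\operatorname{Op}\big(e^{iz\cdot k}m(x+z/2,k)\big),\qquad e^{ip\cdot x}\operatorname{Op}(m)=\operatorname{Op}\big(e^{ip\cdot x}m(x,k-p/2)\big)\tag{6.5}$$
and their adjoints, and expand $m$ to first order. The remainder is $O(t^{-2})$ for $h$. By (4.1), it is $O(t^{-2-\rho}t^{2\rho})$ for $V_t$.

Since $\Pi(\nabla h)\Pi=(\nabla\lambda_+)\Pi$, and $\nabla\Pi$ is off-diagonal with respect to $\Pi$, we have
$$\mathcal L(a\Pi)=(\mathcal Da)\Pi+R,$$
where $R\in t^{-1}\mathcal M$ is Hermitian, off-diagonal and supported in $\operatorname{supp}a$.

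The error $R$ is not integrable in time, so we remove it with a corrector:
$$m_1=\frac{i[\Pi,R]}{2|b|}\in t^{\rho-1}\mathcal M,\qquad\Phi(t)=\operatorname{Op}(a\Pi+m_1).$$
The operator $\Phi(t)$ is self-adjoint and uniformly bounded. From $h=e+|b|(2\Pi-1)$ we get $[h,a\Pi]=0$ and $i[h,m_1]=-R$. Moreover, $\mathcal Lm_1\in t^{\rho-2}\mathcal M$. Thus (6.4), Lemma 6.1 and the sharp Gårding inequality give
$$\partial_t\Phi+i[h(D)+V_t,\Phi]\ge-C(t^{\rho-2}+t^{-1-\rho}).$$

Choose $\chi_1\in C_c^\infty(\{|y|>1/4\})$ with $\chi_1(x/t)=1$ near $\operatorname{supp}a$. The symbol calculus gives $\Phi=\chi_1(x/t)\Phi+O(t^{-\infty})$. By (4.2),
$$\|(HJ-J(h(D)+V_t))\Phi\|=O(t^{-1-\rho}).$$
Hence $\Psi(t)=J\Phi(t)J^*$ satisfies
$$\partial_t\Psi+i[H,\Psi]\ge-C(t^{\rho-2}+t^{-1-\rho}).\tag{6.6}$$
The right-hand side is integrable because $0<\rho<1$.

### 6.5. The trapped states

For large $t_1$, let $(x_1,k_1)$ be the point at which $y=y_0$, $\eta=1$, $x''=t_1\omega$ and $k''=0$ at time $t_1$. Let $\varphi$ be a normalized Gaussian wave packet centred at $(x_1,k_1)$, with spatial width $t_1^{(1+\rho)/2}$, polarized in $\operatorname{Ran}\Pi(k_1)$.

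Relative to the scales $t_1$ and $t_1^{-\rho}$, its position and momentum widths are both $\hbar^{1/2}$. It is thus a standard coherent state, centred at a point where $a=1$. As $t_1\to\infty$,
$$\langle\varphi,\Phi(t_1)\varphi\rangle\to1,\qquad\|J^*J\varphi-\varphi\|\to0.$$
Fix $t_1$ large and put $\psi=e^{it_1H}J\varphi$. Then $\|\psi\|\le1$, and (6.6) gives
$$\langle e^{-itH}\psi,\Psi(t)e^{-itH}\psi\rangle\ge\tfrac12\qquad\text{for all }t\ge t_1.\tag{6.7}$$

Since $\Phi(t)$ is localized in $|x|\ge t/4$, we have $\Psi(t)\to0$ strongly. The pure point component of $\psi$ has a precompact orbit, so it does not contribute to (6.7) as $t\to\infty$. The lower limit of the left side is therefore at least $1/2$ with $\psi$ replaced by its continuous component $\psi_c$.

Let $Y=\{k\in\mathcal N:|k''|\le\tau^2\}$, a compact null set. Let $f\in C^\infty(\mathbb T;[0,1])$ equal $1$ near $Y$. For large $t$, we have $f=1$ near the $k$-support of $a$. The first formula in (6.5) then gives
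$$(1-f(D))\Psi(t)=J(1-f(D))\Phi(t)J^*\to0$$
in norm. By Lemma 3.3,
$$\tfrac12\le\sup_t\|\Psi(t)\|\cdot\Big\|\int f\,dE^+\,\psi_c\Big\|.$$
Letting $f$ decrease to $1_Y$ shows that $E^+(Y\times\mathbb R)\psi_c\ne0$.

So $E^+(Y\times\mathbb R)\mathcal H_c$ is a nonzero invariant subspace of $\mathcal H_{ac}(H)$, and is therefore infinite-dimensional. By (3.5), it is orthogonal to the range of every wave operator in the statement. This proves Theorem 2. ∎
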